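\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}

\title{KPZ equation tails and universality for arbitrary initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-point distribution of the KPZ equation with no assumption on the initial data. We give an explicit centering, a Hopf--Lax formula corrected by entropy, around which the height fluctuates on a scale of at most time$^{1/3}$. Both tails obey the narrow wedge bounds, with optimal coefficients and with constants that do not depend on the data. In fact, the height is distributed as a Lipschitz function of the narrow wedge height, with a universal Lipschitz constant. We also find all possible long-time limit laws on this scale: they are the maxima of a constant and independent values of the KPZ fixed point. These results hold for the integral of the KPZ sheet against any measure on the plane, and they imply a Borell--TIS type inequality for the Airy sheet.
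\end{abstract}

\section{Introduction}

Can some choice of initial data make the Kardar--Parisi--Zhang (KPZ) equation fluctuate much more than it does from the narrow wedge, or drive it out of its universality class? Corwin and Ghosal \cite{CGb} proved tail bounds on the scale time$^{1/3}$ for data which lie below a subcritical parabola and are bounded below on some interval. Their constants depend on these constraints, whose role is to confine the relevant part of the data to a bounded number of correlation lengths. We remove the constraints. Theorems \ref{t:tails} and \ref{t:lip} give tail and concentration bounds which hold simultaneously for all deterministic initial data, and Theorem \ref{t:limit} lists every limit law that can occur on this scale.

The KPZ equation is
\[
\partial_T\cH=\tfrac12\partial_X^2\cH+\tfrac12(\partial_X\cH)^2+\xi ,
\]
where $\xi$ is space-time white noise. Its Cole--Hopf solution is $\cH=\log\cZ$, where $\cZ$ solves the stochastic heat equation $\partial_T\cZ=\frac12\partial_X^2\cZ+\cZ\xi$. If $\cZ(s,x;t,y)$ is the Green's function of the latter \cite{AKQ,AJRS}, then the solution started from a nonzero, locally finite measure $\cZ_0$ is $\cZ(t,y)=\int\cZ(0,x;t,y)\cZ_0(dx)$.

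Throughout, $T\ge1$ and $\beta:=T^{1/3}$. Define the stationary KPZ sheet
\[
\cS_T(x,y):=\frac{\log\cZ(0,2\beta^2x;2T,2\beta^2y)+\frac{T}{12}}{\beta}+(x-y)^2 .
\]
The variable $\Upsilon_T:=\cS_T(0,0)$ is the centered and scaled narrow wedge height. For a finite nonzero Borel measure $\mu$ on $\R^2$, set
\begin{equation}\label{e:h}
h^\mu_T:=\frac1\beta\log\int e^{\beta\cS_T(x,y)}\,\mu(dx,dy).
\end{equation}
This covers every initial condition. Indeed,
\begin{equation}\label{e:data}
\frac{\cH(2T,X)+\frac{T}{12}}{T^{1/3}}=h_T^\mu
\end{equation}
when $\mu$ is the image of $e^{-(X-x)^2/4T}\cZ_0(dx)$ under $x\mapsto(x,X)/2\beta^2$. We will see that the solution is almost surely infinite if this measure has infinite mass. Measures which are not carried by a line describe, for instance, solutions integrated against a test measure. Our centering is the following.

\begin{defn}\label{d:m}
A \emph{cell} is a square $Q=u+[0,1)^2$ with corner $u\in\mathbb{Z}^2$. Put $m_Q:=\beta^{-1}\log\mu(Q)$ and
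\[
I(s):=\sup_{0\le k\le\beta}\Big\{ks-\frac{k^3}{12}\Big\}=
\begin{cases}
0,&s\le0,\\
\frac43s^{3/2},&0\le s\le\beta^2/4,\\
\beta s-\beta^3/12,&s\ge\beta^2/4.
\end{cases}
\]
Then $\fm=\fm_T(\mu)$ is the unique real number for which
\begin{equation}\label{e:m}
\sum_{Q:\,\mu(Q)>0}e^{-I(\fm-m_Q)}=\frac12 .
\end{equation}
\end{defn}

Our first main result bounds both tails around $\fm$.

\begin{thm}\label{t:tails}
For every $\epsilon\in(0,1)$ there exists $s_0$, depending only on $\epsilon$, such that for all $T\ge1$, all finite nonzero measures $\mu$ on $\R^2$ and all $s\ge s_0$,
\begin{align}
\PP\big(h^\mu_T\le\fm_T(\mu)-s\big)&\le\PP\big(\Upsilon_T\le-(1-\epsilon)s\big),\label{e:low}\\
\PP\big(h^\mu_T\ge\fm_T(\mu)+s\big)&\le e^{-\frac43(1-\epsilon)s^{3/2}}.\label{e:up}
\end{align}
\end{thm}

\begin{rem}
By the known narrow wedge estimates \cite{CGa,CCR}, the right side of \eqref{e:low} decays like $e^{-s^3/12}$ for $s\ll T^{2/3}$ and like $e^{-\frac{4}{15\pi}T^{1/3}s^{5/2}}$ for $s\gg T^{2/3}$, up to the loss of $\epsilon$ in the exponent. A point mass shows that none of the coefficients can be improved. For the data allowed in \cite{CGb}, $\fm$ is within a bounded distance of the centering used there, so Theorem \ref{t:tails} contains the upper bounds of that paper for this class and $T\geq1$.
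\end{rem}

\begin{rem}
In general $\fm$ is far from both the Hopf--Lax value $\max_Qm_Q$ and the annealed value $\beta^{-1}\log\EE e^{\beta h_T^\mu}$. If $\mu$ gives mass one to each of $N$ cells, then $\fm=(\frac34\log2N)^{2/3}$ for $\log 2N\le T/6$, and $\fm=\beta^{-1}(\log2N+T/12)$ otherwise. This is the freezing transition of a random energy model. We always have $\fm\ge\beta^{-1}\log\mu(\R^2)$; see \eqref{e:L}. Applying \eqref{e:low} to finite parts of an infinite measure thus shows that \eqref{e:h} is then almost surely infinite.
\end{rem}

Our second main result compares the entire distribution with that of the narrow wedge.

\begin{thm}\label{t:lip}
There is a universal constant $C_0$ with the following property. For all $T\ge1$ and all finite nonzero $\mu$, there is a nondecreasing $C_0$-Lipschitz function $\Psi:\R\to\R$ such that
\[
h^\mu_T\overset{d}{=}\Psi(\Upsilon_T).
\]
In particular, there is a universal $C$ such that every solution of the KPZ equation with deterministic initial data which is finite at $(2T,X)$ satisfies $\Var\cH(2T,X)\le CT^{2/3}$.
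\end{thm}

\subsection{Proof sketch}

Once the hypotheses on the data are dropped, a union bound over cells no longer suffices. The number of competing cells is unrestricted, and the typical value of $h^\mu_T$ may be produced by a cell which is arbitrarily deep in its own upper tail. We use three ingredients.

The first is that $h^\mu_T$ is a limit of convex functions of Gaussian variables, so Ehrhard's inequality applies to it. This lets us differentiate tail estimates, and it upgrades a bound on a quantile of fixed order to a bound on the whole lower tail.

The second is a decoupling of distant cells with stretched exponential error, uniformly in $T$ (Proposition \ref{p:dec}). The polymers attached to two distant cells may share an endpoint or cross. We confine them to tubes, using the invariance of white noise under time-dependent shears. We then resample the noise during the short time in which the tubes meet.

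The third is a dichotomy. If $\fm$ is close to $\beta^{-1}\log\mu(\R^2)$, then Jensen's inequality compares $h^\mu_T$ directly with $\Upsilon_T$. If not, then many cells contribute, each with small probability. We select a sparse family of them and show that it exceeds a level near $\fm$ about as often as an independent family would. In this case the lower tail is thinner than that of $\Upsilon_T$.

\subsection{Limit laws and the KPZ fixed point}

Let $\cS(x,y):=\mathcal{L}(0,x;1,y)+(x-y)^2$, where $\mathcal L$ is the directed landscape \cite{DOV}. Thus $\cS$ is the stationary Airy sheet, and $\cS(0,0)$ has the GUE Tracy--Widom law. Let $\cS^{(1)},\cS^{(2)},\ldots$ be independent copies of $\cS$.

\begin{thm}\label{t:limit}
Let $T_n\to\infty$ and let $\mu_n$ be any finite nonzero measures on $\R^2$. Along a subsequence, $h^{\mu_n}_{T_n}-\fm_{T_n}(\mu_n)$ converges in law, and with all moments, to a variable of the form
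\begin{equation}\label{e:H}
H=\max\Big\{c_*,\ \sup_{i\ge1}\ \sup_{u\in\R^2}\big(\cS^{(i)}(u)+F_i(u)\big)\Big\},
\end{equation}
where $c_*\in[-\infty,\infty)$ and the $F_i:\R^2\to[-\infty,\infty)$ are upper semicontinuous. Moreover:
\begin{enumerate}
\item[(i)] $H$ is constant if and only if $\fm_{T_n}(\mu_n)-\max_Qm_Q\to\infty$ along the subsequence.
\item[(ii)] If $H$ has no atom, then the convergence holds in total variation.
\item[(iii)] Conversely, every almost surely finite variable of the form \eqref{e:H} is the limit in law of some sequence $h^{\mu_n}_{T_n}$ with $T_n\to\infty$.
\end{enumerate}
\end{thm}

For the measures in \eqref{e:data} we may assume, by stationarity, that $X=0$. The $F_i$ are then equal to $-\infty$ off the line $y=0$. Each inner supremum in \eqref{e:H} is the value at time $1$ and position $0$ of the KPZ fixed point \cite{MQR} started from $F_i(x,0)+x^2$. So no deterministic data, however they vary with $T$, produce anything on the scale $T^{1/3}$ other than maxima of constants and independent fixed points. Part (i) is an explicit criterion for the variance to be of order exactly $T^{2/3}$.

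Theorem \ref{t:tails} also has a zero temperature form. Given $F:\R^2\to[-\infty,\infty)$, not identically $-\infty$, put
\[
\fm_\infty(F):=\inf\Big\{r:\ \sum_Q\exp\Big(-\tfrac43\big(r-\sup\nolimits_QF\big)_+^{3/2}\Big)\le\tfrac12\Big\}.
\]

\begin{cor}\label{c:airy}
If $\fm_\infty(F)=\infty$, then $\sup(\cS+F)=\infty$ almost surely. Otherwise, for $s\ge s_0(\epsilon)$, the bounds \eqref{e:low} and \eqref{e:up} hold with $\sup(\cS+F)$, $\fm_\infty(F)$ and $\cS(0,0)$ in place of $h^\mu_T$, $\fm_T(\mu)$ and $\Upsilon_T$.
\end{cor}

\begin{proof}
If $F>-\infty$ at only finitely many points, apply Theorem \ref{t:tails} to $\mu=\sum_ue^{\beta F(u)}\delta_u$ and let $T\to\infty$, using Proposition \ref{p:in}(5). In general, restrict $F$ to finite sets which increase to a dense subset of its graph. Both $\sup(\cS+F)$ and $\fm_\infty(F)$ are the increasing limits of the restricted quantities. The difference between strict and weak inequalities is absorbed by decreasing $\epsilon$.
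\end{proof}

\subsection{Previous work and further directions}

The closest earlier results are those of Corwin and Ghosal \cite{CGb} and of Ganguly and Hegde \cite{GH}. The latter obtained the coefficient $4/3$ in the upper tail for a similar class of data. Upper tail large deviations are treated in \cite{DT,GL}, and the narrow wedge lower tail in \cite{CGa,Tsai,CC,CCR}. More recent work on lower tails concerns flat data at a fixed time \cite{Pu} and asymptotically quadratic data for the KPZ fixed point \cite{QR}. In all of these the data are specified or are subject to growth conditions. We are not aware of an earlier bound on the scale $T^{1/3}$, even for the variance, which holds for all data with one constant.

Convergence of the KPZ equation to the KPZ fixed point is due to Quastel and Sarkar \cite{QS} and to Vir\'ag \cite{Vir}. Wu \cite{Wu} proved convergence of the sheet, which we use as an input. Our contribution in Theorem \ref{t:limit} is to account for the part of the data outside of any bounded window. Sarkar and Vir\'ag \cite{SV} characterized the data for which the fixed point is finite everywhere up to a given time. Corollary \ref{c:airy} gives the criterion at a single space-time point.

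Several of our ideas have precedents. The form of $\fm$ is suggested by the random energy model \cite{Der,BBM} and by the passage from quenched to annealed behavior in \cite{CM}. Gaussian convexity has been used for small deviations and for free energies in \cite{PV,Chen}, and for the critical two-dimensional KPZ equation in \cite{B26}. Shear arguments go back at least to \cite{Mej,BCK}. Path localization for the continuum polymer was proved by other means in \cite{DZ}, and qualitative mixing under shears appears in \cite{CJ}. The splitting into clusters in the proof of Theorem \ref{t:limit} is in the spirit of \cite{MV}.

Two limitations should be noted. We do not know whether $C_0=1$ is admissible in Theorem \ref{t:lip}. Also, we prove only upper bounds on the tails. They cannot be reversed for all data, by Theorem \ref{t:limit}(i), and we do not address the exact decay for a given initial condition.

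\medskip
\noindent\textbf{Outline.} Section \ref{s:tools} collects the inputs and the convexity properties of the continuum polymer. Section \ref{s:cell} treats a single cell. Sections \ref{s:low} and \ref{s:up} prove \eqref{e:low} and \eqref{e:up}. Section \ref{s:last} proves Theorems \ref{t:lip} and \ref{t:limit}. The constants $c,C>0$ are universal and may change from line to line.

\section{The KPZ sheet and the continuum polymer}\label{s:tools}

We rely on the following known results. Put $J(s):=\min\{s^3,\beta s^{5/2}\}$.

\begin{prop}\label{p:in}
The following hold, with constants uniform in $T\ge1$.
\begin{enumerate}
\item[(1)] \cite{AJRS} The field $\cS_T$ is continuous. Its law is invariant under translations of $\R^2$ and under exchange of the coordinates.
\item[(2)] For $s\ge C$,
\[
\PP(\Upsilon_T\ge s)=e^{-\frac43s^{3/2}+O(s^{3/4})},\qquad e^{-CJ(s)}\le\PP(\Upsilon_T\le-s)\le e^{-cJ(s)} .
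\]
The first estimate is \cite[Theorem 2]{GH}. In the second, the lower bound follows from \cite[Theorem 1.1]{CGa} and the upper bound from \cite[Section 2]{CCR}.
\item[(3)] \cite[Theorem 1.3]{CGH} For $|y|\le1$ and $a>0$, we have $\PP(|\cS_T(0,y)-\cS_T(0,0)|>a|y|^{1/2})\le Ce^{-ca}$.
\item[(4)] \cite{BG} Let $\mathbf a_1>\mathbf a_2>\cdots$ be the Airy point process and let $E_i$ be independent standard exponential variables, independent of it. Then $e^{\beta\Upsilon_T}\overset{d}{=}\sum_ie^{\beta\mathbf a_i}E_i$.
\item[(5)] \cite[Theorem 1.6]{Wu} As $T\to\infty$, $\cS_T\to\cS$ in law, locally uniformly.
\end{enumerate}
\end{prop}

Item (4) restates the identity $\EE\exp(-ue^{\beta\Upsilon_T})=\EE\prod_i(1+ue^{\beta\mathbf a_i})^{-1}$. By (1), (3) and dyadic chaining, the oscillation of $\cS_T$ on a square of side $\eta\le1$ satisfies
\begin{equation}\label{e:osc}
\PP(\mathrm{osc}>a)\le Ce^{-ca/\sqrt\eta}.
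\end{equation}
Integrating (2) gives, for $\epsilon>0$ and all $k\ge0$,
\begin{equation}\label{e:mom}
\EE e^{k\Upsilon_T}\le C_\epsilon e^{(1+\epsilon)k^3/12}.
\end{equation}
Let $\bar\cZ$ be the Green's function divided by the heat kernel, so that $\EE\bar\cZ=1$. Then
\begin{equation}\label{e:Zbar}
e^{\beta\cS_T(x,y)}=\frac{e^{T/12}}{\sqrt{4\pi T}}\,\bar\cZ(0,2\beta^2x;2T,2\beta^2y).
\end{equation}
Taking expectations in (4) at time $k^3$ shows that $\EE\sum_ie^{k\mathbf a_i}\le e^{k^3/12}$ for $k\ge1$. Since $x\mapsto x^{k/\beta}$ is subadditive for $k\le\beta$, and $\EE E_i^{k/\beta}\le1$, we get
\begin{equation}\label{e:frac}
\EE e^{k\Upsilon_T}\le e^{k^3/12},\qquad 1\le k\le\beta .
\end{equation}
Finally, if $\nu$ is a probability measure and $f$ is convex, then (1) and Jensen's inequality give
\begin{equation}\label{e:jensen}
\EE f\big(e^{\beta h^\nu_T}\big)\le\EE f\big(e^{\beta\Upsilon_T}\big).
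\end{equation}

We next recall the continuum polymer \cite{AKQ}, viewed as a Gaussian multiplicative chaos on path space as in \cite{QRV}. Let $\nu$ be a probability measure on $\R^2$ and let $Z=\int\bar\cZ(0,x;t,y)\nu(dx,dy)\in L^2$. Let $W$ be the law of a Brownian bridge $\omega$ on $[0,t]$ whose endpoints have law $\nu$. By the Cameron--Martin and Feynman--Kac formulas, for bounded Borel $V$ of compact support,
\begin{equation}\label{e:S}
\EE\big[Z\,e^{\xi(V)-\|V\|_2^2/2}\big]=\int\exp\Big(\int_0^tV(s,\omega_s)\,ds\Big)W(d\omega).
\end{equation}
These identities determine $Z$. Let $\mathcal F_n$ be generated by the integrals $\xi(B)$ over the dyadic space-time squares $B\subset[-n,n]^2$ of side $2^{-n}$. Let $\ell_B$ be the time that $(s,\omega_s)$ spends in $B$. For a Borel set $A$ of paths, put
\begin{equation}\label{e:Zn}
Z_n(A):=\int_A\exp\Big(\sum_B\frac{\ell_B\,\xi(B)-\ell_B^2/2}{|B|}\Big)W(d\omega).
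\end{equation}
This is a nonnegative martingale in $n$. When $A$ is the whole path space it equals $\EE[Z|\mathcal F_n]$, by \eqref{e:S}. Hence $Z_n(A)$ converges almost surely and in $L^2$ to a variable $Z(A)$.

The variable $Z(A)$ satisfies \eqref{e:S} with the integral restricted to $A$. This is immediate for step functions $V$, and it extends to all $V$ because $\omega_s$ has a density for $0<s<t$. It follows that if all paths in $A$ stay in a space-time region, then $Z(A)$ depends only on the noise in that region. Also, $Z(\cdot)$ is additive and $\EE Z(A)=W(A)$, so $Z(\cdot)$ is almost surely subadditive along any given sequence of sets.

Let $\Phi$ be the standard normal distribution function. We call a real random variable $Y$ \emph{Gaussian convex} if $r\mapsto\Phi^{-1}(\PP(Y\le r))$ is concave. Equivalently, $Y\overset{d}{=}\psi(N)$ for a standard normal $N$ and a convex nondecreasing $\psi$, which we call the \emph{quantile map} of $Y$. Let $G$ be a Gumbel variable independent of $\xi$, with $\PP(G\le x)=\exp(-e^{-x})$.

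\begin{lemma}\label{l:convex}
The variables $\log Z$, $h^\mu_T$ and $h^\mu_T+G/\beta$ are Gaussian convex. Any finite family $h_T^{\mu_1},\dots,h_T^{\mu_n}$ is positively associated.
\end{lemma}

\begin{proof}
The logarithm of \eqref{e:Zn} is a convex nondecreasing function of the independent Gaussians $\xi(B)$. The law of $G$ is a limit of affinely normalized maxima of independent Gaussians. Convex functions of Gaussian vectors are Gaussian convex by Ehrhard's inequality \cite{Ehr}. Nondecreasing functions of independent variables are associated by Harris' inequality. Both properties pass to limits in law.
\end{proof}

We use association through Newman's inequality \cite{New}. If $(X_j,Y_l)_{j,l}$ is associated and square integrable, and $f,g$ are $1$-Lipschitz in each coordinate, then
\begin{equation}\label{e:newman}
|\Cov(f(X),g(Y))|\le\sum_{j,l}\Cov(X_j,Y_l).
\end{equation}
This holds because $\sum_jX_j\pm f(X)$ and $\sum_lY_l\pm g(Y)$ are nondecreasing functions. By induction, associated variables $U_j\in[0,1]$ satisfy
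\begin{equation}\label{e:prod}
\EE\prod_j(1-U_j)\le\exp\Big(-\sum_j\EE U_j\Big)+\sum_{j<l}\Cov(U_j,U_l).
\end{equation}

The last tool is a crude concentration bound, valid for all durations.

\begin{lemma}\label{l:crude}
For each $\tau>0$ there is a number $b_\tau$ with the following property. Let $w\ge1$, and let $\nu$ be a probability measure on a product of two intervals of length $w\tau^{2/3}$. Then $Y=\log\int\bar\cZ(0,x;2\tau,y)\nu(dx,dy)$ satisfies
\[
\PP\big(|Y-b_\tau|>a\max\{\tau^{1/3},\tau^{1/4}\}\big)\le Cw^2e^{-ca},\qquad a>0 .
\]
\end{lemma}

\begin{proof}
For $\tau\ge1$, use \eqref{e:Zbar}, Proposition \ref{p:in}(2), \eqref{e:osc} and a union bound over $O(w^2)$ cells.

For $\tau<1$ take $b_\tau=0$. The $n$th Wiener chaos component of $\bar\cZ$ has squared $L^2$ norm $\sqrt\pi(\tau/2)^{n/2}/\Gamma(\frac{n+1}2)$. By hypercontractivity, $\|e^Y\|_p^2\le\|\bar\cZ\|_p^2\le1+Cp\sqrt\tau$ for $2\le p\le2\tau^{-1/2}$. Taking $p=2\tau^{-1/4}$ gives $\EE e^{pY}\le C$, which proves the bound for the upper tail.

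Taking $p=2$ gives $\Var e^Y\le C\sqrt\tau$. Since $\EE e^Y=1$, Cantelli's inequality shows that $\PP(e^Y\ge1-\tau^{1/4}/2)\ge c$. So the quantile map $\psi$ of $Y$ satisfies $\psi(g_0)\ge-\tau^{1/4}$ for a universal $g_0$. The upper tail bound gives $\psi(g_0+1)\le C\tau^{1/4}$. By convexity, $\psi(g)\ge-C\tau^{1/4}(1+|g|)$ for all $g$, which proves the bound for the lower tail.
\end{proof}

\section{Upper tail of a single cell}\label{s:cell}

From now on we omit the subscript $T$. Note that $I'(s)=\min\{2\sqrt s,\beta\}$ and $I(s)\ge I'(s)^3/6$ for $s\ge0$. Set $\varphi(x):=1-\exp(-e^{\beta x})$. For a probability measure $\nu$ carried by one cell, define
\[
q_\nu(s):=\EE\varphi(h^\nu-s)=\PP(h^\nu+G/\beta>s).
\]

\begin{lemma}\label{l:cell}
For all such $\nu$ and all $s\ge1$,
\begin{equation}\label{e:cell}
|\log q_\nu(s)+I(s)|\le C+20\log I'(s).
\end{equation}
Furthermore, there is a universal $\kappa_0$ such that whenever $I'(s)\ge\kappa_0$,
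\begin{equation}\label{e:hazard}
\tfrac12I'(s)\le-(\log q_\nu)'(s)\le2I'(s).
\end{equation}
\end{lemma}

\begin{proof}
Write $\kappa=I'(s)\in[1,\beta]$ and note that $\varphi(x)\le e^{\kappa x}$.

We start with the upper bound on $q_\nu$. If $s\ge\beta^2/4$, then $q_\nu(s)\le\EE e^{\beta(h^\nu-s)}\le e^{-I(s)}$ by \eqref{e:Zbar}. Otherwise $I(s)=\kappa^3/6$. Divide the cell into $n^2$ equal squares, where $n=\lceil\kappa^{10}\rceil$. By \eqref{e:osc}, the probability that $\cS_T$ oscillates by more than $1/\kappa$ on one of them is at most $Cn^2e^{-c\kappa^4}\le Ce^{-I(s)}$. Off this event, $\varphi(h^\nu-s)\le e\sum_ue^{\kappa(\cS_T(u)-s)}$, where $u$ runs over the centers of the squares. Now \eqref{e:frac} gives $q_\nu(s)\le C\kappa^{20}e^{-I(s)}$.

For the lower bound, put $s_*=\kappa^2/4=\min\{s,\beta^2/4\}$. By \eqref{e:jensen} and Proposition \ref{p:in}(4),
\[
q_\nu(s)\ge\EE\varphi(\Upsilon-s)\ge\EE\frac{e^{\beta(\mathbf a_1-s)}}{1+e^{\beta(\mathbf a_1-s)}}\ge\tfrac12e^{-\beta(s-s_*)}\,\PP(\mathbf a_1\ge s_*).
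\]
The Tracy--Widom tail \cite{TW} satisfies $\PP(\mathbf a_1\ge s_*)\ge c\kappa^{-3}e^{-\frac43s_*^{3/2}}$. Since $\frac43s_*^{3/2}+\beta(s-s_*)=I(s)$, this proves \eqref{e:cell}.

For \eqref{e:hazard}, write $-\log q_\nu=\Lambda\circ g$, where $\Lambda=-\log(1-\Phi)$. The function $g$ is smooth, increasing and, by Lemma \ref{l:convex}, concave. Below, $o(1)$ tends to zero as $\kappa\to\infty$, uniformly in $T$, $s$ and $\nu$.

By \eqref{e:cell}, $\Lambda\circ g=(1+o(1))I(s)$ throughout $[s-1,s+1]$. Since $\Lambda'\sim\sqrt{2\Lambda}$ at $+\infty$, the function $\Lambda'\circ g$ is constant on this interval up to a factor $1+o(1)$. As $g'$ is nonincreasing, $(\Lambda\circ g)'(s)$ lies, up to such a factor, between the increments of $\Lambda\circ g$ over $[s,s+1]$ and over $[s-1,s]$. By \eqref{e:cell}, both increments equal $(1+o(1))\kappa$.
\end{proof}

We fix some notation for the next two sections. For a cell with $\mu(Q)>0$, let $\nu_Q$ be the normalized restriction of $\mu$ to $Q$, and write $h_Q=h^{\nu_Q}$ and $q_Q=q_{\nu_Q}$. Then
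\begin{equation}\label{e:split}
e^{\beta h^\mu}=\sum_Qe^{\beta(m_Q+h_Q)} .
\end{equation}
Set
\[
L_Q:=\fm-m_Q>0,\qquad K(\mu):=\min_QI'(L_Q),\qquad L:=\fm-\beta^{-1}\log\mu(\R^2).
\]
Inserting $\beta s-\beta^3/12\le I(s)\le\beta s$, valid for $s\ge0$, into \eqref{e:m} gives $0<L\le\beta^2/12+\beta^{-1}\log2\le\beta^2$. Since $L_Q\ge L$, we conclude that
\begin{equation}\label{e:L}
0<L\le K(\mu)^2 .
\end{equation}

\section{Lower tail under arbitrary initial data}\label{s:low}

The following proposition shows that the lower tail is very thin when no single cell is likely to reach the level $\fm$.

\begin{prop}\label{p:spread}
For all $M\ge1$ and $a\in(0,1]$ there exists $K_0=K_0(M,a)$ such that, for all $T\ge1$ and all $\mu$ with $K(\mu)\ge K_0$,
\[
\PP(h^\mu\le\fm-s)\le e^{-MK(\mu)^2s^2},\qquad s\ge a .
\]
\end{prop}

Its proof rests on the following decoupling.

\begin{prop}\label{p:dec}
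There is a universal $D_0$ such that the following holds for $T\ge1$ and $D\ge D_0$. Let $\nu_1,\nu_2$ be probability measures carried by two cells whose corners are at $\ell^\infty$ distance at least $D$. On an enlarged probability space there are independent variables $h_1',h_2'$ with $h_i'\overset{d}{=}h^{\nu_i}$ and
\[
\PP\big(|h^{\nu_i}-h_i'|>D^{-1/20}\big)\le\exp(-D^{1/20}),\qquad i=1,2 .
\]
\end{prop}

We first deduce \eqref{e:low}, and then prove the two propositions in turn.

\subsection{Proof of \eqref{e:low}}

By Proposition \ref{p:in}(2), there is a universal $C_1\ge1$ with $\PP(\Upsilon\le-s)\ge e^{-C_1s^3}$ for large $s$.

Suppose first that $L\ge\epsilon s/4$. Then $K(\mu)^2\ge\epsilon s/4$ by \eqref{e:L}. If $s_0$ is large, Proposition \ref{p:spread} applies with $M=4C_1/\epsilon$ and $a=1$. It bounds the left side of \eqref{e:low} by $e^{-C_1s^3}$, which suffices.

Suppose next that $L<\epsilon s/4$. Apply Markov's inequality, and then \eqref{e:jensen} to $\mu/\mu(\R^2)$. This gives
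\begin{align*}
\PP(h^\mu\le\fm-s)&\le e\,\EE\exp\big(-e^{\beta(\Upsilon-L+s)}\big)\\
&\le e\,\PP\big(\Upsilon\le-(1-\tfrac\epsilon2)s\big)+e\exp(-e^{\epsilon s/4})
\le2e\,\PP\big(\Upsilon\le-(1-\tfrac\epsilon2)s\big)
\end{align*}
for $s\ge s_0$. The function $x\mapsto-\log\PP(\Upsilon\le-x)$ is convex, by Lemma \ref{l:convex} and the log-concavity of $\Phi$. By Proposition \ref{p:in}(2), its slope is therefore at least $c$ for $x\ge C$. So for large $s_0$ the factor $2e$ is absorbed on replacing $\epsilon/2$ by $\epsilon$. \qed

\subsection{Proof of Proposition \ref{p:spread}}

Fix a large universal multiple $N$ of $M^2$, so that
\begin{equation}\label{e:N}
\Phi^{-1}(2e^{-N})\le-\sqrt N,\qquad\frac{N}{128\log^2(2N)}\ge M+1 .
\end{equation}
We take $K=K(\mu)$ to be large in terms of $N$ and $a$.

\medskip
\noindent\emph{Step 1: a sparse family of cells.} Sort the cells according to the integer $i\ge0$ for which $I'(L_Q)\in[2^iK,2^{i+1}K)$. By \eqref{e:m}, some class contributes at least $2^{-i}/4$ to $\sum_Qe^{-I(L_Q)}$. Fix such a class and put $\kappa=2^iK$ and $D=\lceil\kappa^{100}\rceil$. Split the class according to the residue of the corner in $(\mathbb Z/D\mathbb Z)^2$. One part contributes at least $1/(4\kappa D^2)$. It contains a finite family $\mathcal Q$ with
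\[
\frac1{8\kappa D^2}\le\sum_{Q\in\mathcal Q}e^{-I(L_Q)}\le\frac12 .
\]
Define $\lambda(r):=\sum_{Q\in\mathcal Q}q_Q(r-m_Q)$. For $|r-\fm|\le2$ and $Q\in\mathcal Q$ we have $I'(r-m_Q)\in[\kappa/2,4\kappa]$. Lemma \ref{l:cell} therefore gives $|\log\lambda(\fm)|\le C\log\kappa$ and
\begin{equation}\label{e:haz2}
\kappa/4\le-\frac{d}{dr}\log q_Q(r-m_Q)\le8\kappa,\qquad|r-\fm|\le2 .
\end{equation}
The same bounds hold for $-(\log\lambda)'$. Hence there are $r_1<r_0$ with $\lambda(r_0)=1/2$ and $\lambda(r_1)=N$, and they satisfy
\begin{equation}\label{e:r}
|r_1-\fm|\le a/2,\qquad r_0-r_1\le4\log(2N)/\kappa .
\end{equation}

\noindent\emph{Step 2: covariances.} For $Q\in\mathcal Q$ put $s_Q=r_1-m_Q$, $U_Q=\varphi(h_Q-s_Q)$ and $p_Q=\EE U_Q=q_Q(s_Q)$. We claim that
\begin{equation}\label{e:L4}
\|U_Q\|_4\le e^{C\kappa^3}p_Q .
\end{equation}
If $s_Q\le\beta^2/4$, then $I(s_Q)\le C\kappa^3$, and \eqref{e:L4} follows from $U_Q\le1$ and \eqref{e:cell}. Otherwise $\beta=I'(s_Q)\le4\kappa$. In that case \eqref{e:jensen} and \eqref{e:mom} give
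\[
\|U_Q\|_4\le e^{-\beta s_Q}\|e^{\beta\Upsilon}\|_4\le e^{-\beta s_Q+C\kappa^3},
\]
while \eqref{e:cell} gives $p_Q\ge e^{-\beta s_Q-C\kappa^3}$. This proves the claim.

Distinct cells $Q,Q'\in\mathcal Q$ are at distance at least $D$. We apply Proposition \ref{p:dec}, using H\"older's inequality on the exceptional event. Together with \eqref{e:haz2} and \eqref{e:L4}, this yields
\begin{align*}
\EE U_QU_{Q'}&\le q_Q(s_Q-\kappa^{-5})\,q_{Q'}(s_{Q'}-\kappa^{-5})+\|U_Q\|_4\|U_{Q'}\|_4\big(2e^{-\kappa^5}\big)^{1/2}\\
&\le(1+C\kappa^{-4})\,p_Qp_{Q'} .
\end{align*}

\noindent\emph{Step 3: from two quantiles to the whole tail.} Let $\mu'$ be the restriction of $\mu$ to the cells of $\mathcal Q$, and let
\[
F(r):=\PP(h^{\mu'}+G/\beta\le r)=\EE\prod_{Q\in\mathcal Q}\big(1-\varphi(h_Q+m_Q-r)\big).
\]
Then $F(r_0)\ge1-\lambda(r_0)=1/2$. The $U_Q$ are associated, so \eqref{e:prod} and Step 2 give
\[
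F(r_1)\le e^{-N}+C\kappa^{-4}N^2\le2e^{-N}.
\]
The function $\Phi^{-1}\circ F$ is concave by Lemma \ref{l:convex}. It is nonnegative at $r_0$ and at most $-\sqrt N$ at $r_1$. By \eqref{e:r}, for $s\ge a$,
\[
\Phi^{-1}\big(F(\fm-s)\big)\le-\frac{\sqrt N\,\kappa}{4\log(2N)}\,(r_1-\fm+s)\le-\frac{\sqrt N\,\kappa s}{8\log(2N)} .
\]
Finally, $h^\mu\ge h^{\mu'}$ and $\PP(G\le0)=e^{-1}$. Using \eqref{e:N} and $\Phi(-x)\le e^{-x^2/2}$, we obtain
\[
\PP(h^\mu\le\fm-s)\le eF(\fm-s)\le e^{1-(M+1)\kappa^2s^2}.
\]
This proves the proposition, because $\kappa\ge K\ge1/a$. \qed

\subsection{Proof of Proposition \ref{p:dec}}

Put $R=D^{1/4}$ and $\delta=D^{-1/2}$, and assume that $D$ is large. Let $(x_i,y_i)$ be the corners of the two cells, and let $\gamma_i(v)=(1-v)x_i+vy_i$ for $v\in[0,1]$. Let $Z_i(\cdot)$ be the polymer weights of Section \ref{s:tools} on $[0,2T]$, with endpoint law $\nu_i$ dilated by $2\beta^2$. Write $Z_i$ for the total weight. By \eqref{e:Zbar}, $h^{\nu_i}$ equals $\beta^{-1}\log Z_i$ plus a deterministic constant.

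\medskip
\noindent\emph{Step 1: confinement to a tube.} Consider the set of paths
\[
\mathsf T_i:=\big\{\omega:\ |\omega_{2Tv}-2\beta^2\gamma_i(v)|\le2\beta^2R\ \text{ for all }v\in[0,1]\big\}.
\]
We claim that
\begin{equation}\label{e:tube}
\PP\big(Z_i(\mathsf T_i^c)>e^{-R}Z_i\big)\le Ce^{-cR}.
\end{equation}
Under $W$, the difference between $\omega$ and the chord joining its endpoints is
\[
\sqrt{2T}\sum_{n\ge0}\ \sum_{0\le k<2^n}2^{-n/2-1}\zeta_{n,k}\Delta_{n,k}.
\]
Here $\Delta_{n,k}$ is the tent of height one over the $k$th dyadic subinterval of $[0,2T]$ of generation $n$. The $\zeta_{n,k}$ are independent standard normals, independent of the endpoints. Let $\theta_n=\sqrt{8\beta R(n+1)}$. If $|\zeta_{n,k}|\le\theta_n$ for all $n,k$, then $\omega$ is within $C\beta^2\sqrt R$ of its chord, and so $\omega\in\mathsf T_i$.

Fix $n$, $k$ and a sign $\pm$. Let $\eta=\pm\theta_n\sqrt{2T}\,2^{-n/2-1}\Delta_{n,k}$. The sheared field $\xi(s,x+\eta(s))$ is again a white noise. Let $Z_i^\eta$ be the total weight computed from it, so that $Z_i^\eta\overset{d}{=}Z_i$. Translating paths by $\eta$ multiplies $W$ by the density $\exp(\pm\theta_n\zeta_{n,k}-\theta_n^2/2)$. Thus $Z_i^\eta$ satisfies \eqref{e:S} with this density inserted, and its conditional expectations are given by \eqref{e:Zn} with the same density. The density is at least $e^{\theta_n^2/2}$ on $\{\pm\zeta_{n,k}\ge\theta_n\}$. Therefore
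\[
Z_i(\{\pm\zeta_{n,k}\ge\theta_n\})\le e^{-4\beta R(n+1)}Z_i^\eta .
\]
We now apply Lemma \ref{l:crude} with $\tau=T$ and $w=2$, together with a union bound. Off an event of probability at most $Ce^{-cR}$, we have $\log Z_i\ge b_T-\beta R$, and $\log Z_i^\eta\le b_T+\beta R(n+1)$ for all $n$, $k$ and both signs. When these bounds hold,
\[
Z_i(\mathsf T_i^c)\le\sum_{n\ge0}2^{n+1}e^{-2\beta R(n+1)}Z_i\le e^{-R}Z_i ,
\]
which proves \eqref{e:tube}.

\medskip
\noindent\emph{Step 2: construction of the independent variables.} The function $\gamma_1-\gamma_2$ is affine, and its absolute value is at least $D$ at $0$ or at $1$. So the set of $v\in[0,1]$ with $|\gamma_1(v)-\gamma_2(v)|\le2R$ is an interval, possibly empty, of length at most $4R/(D-2R)<\delta$. Choose an interval $[v_-,v_+]\subset[0,1]$ of length $\delta$ which contains it, and set $t_\pm=2Tv_\pm$. We call $[t_-,t_+]\times\R$ the slab. Let $\Omega_i$ be the part of the $i$th tube which lies outside the slab. Then $\Omega_1$ and $\Omega_2$ are disjoint.

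Let $\tilde\xi_1,\tilde\xi_2$ be white noises, independent of each other and of $\xi$. Let $\xi_i$ equal $\xi$ on $\Omega_i$ and $\tilde\xi_i$ elsewhere. Then $\xi_1$ and $\xi_2$ are independent white noises. Define $h_i'$ to be $h^{\nu_i}$ computed from $\xi_i$. These variables are independent and have the required laws.

\medskip
\noindent\emph{Step 3: resampling the slab.} Let $A_i\supset\mathsf T_i$ be the set of paths which satisfy the tube constraint for $v\in[0,v_-]\cup[v_+,1]$. The weight $Z_i(A_i)$ depends only on the noise in $\Omega_i$ and in the slab. So its value $Z_i'(A_i)$ in the noise $\xi_i$ is obtained from $Z_i(A_i)$ by resampling the slab alone.

Let $\mathcal G_n$ be generated by the noise in the slab and by the integrals of $\xi$ over the parts of the squares $B$ in \eqref{e:Zn} which lie outside the slab. The set $A_i$ imposes no constraint at times in $(t_-,t_+)$. By the Markov property of the bridge and \eqref{e:S},
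\[
\EE[Z_i(A_i)\,|\,\mathcal G_n]=\int\bar\cZ(t_-,z;t_+,z')\,\rho_n(dz,dz').
\]
Here $\rho_n$ is a finite nonzero measure which depends only on the noise outside the slab. It is carried by a product of two intervals of length $4\beta^2R$.

Condition on $\rho_n$. Apply Lemma \ref{l:crude} to both copies of the noise in the slab, with
\[
\tau=\delta T,\qquad w=4R\delta^{-2/3}\le4D,\qquad a=\delta^{-1/8}=D^{1/16}.
\]
Note that $\max\{\tau^{1/3},\tau^{1/4}\}\le\delta^{1/4}\beta$. Letting $n\to\infty$, we find that off an event of probability at most $CD^2\exp(-cD^{1/16})$, each of $Z_i(A_i)$ and $Z_i'(A_i)$ is at most $\exp(2\beta D^{-1/16})$ times the other.

Combining this with \eqref{e:tube} for the noises $\xi$ and $\xi_i$ gives
\[
\PP\big(|h^{\nu_i}-h_i'|>2D^{-1/16}+4e^{-R}\big)\le CD^2e^{-cD^{1/16}}+Ce^{-cR}.
\]
For large $D$ this implies the proposition. \qed

\section{Upper tail under arbitrary initial data}\label{s:up}

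\begin{prop}\label{p:up}
For all $T\ge1$ and all $\mu$,
\begin{equation}\label{e:up1}
\PP(h^\mu\ge\fm+s)\le Ce^{-I(s-1)},\qquad s\ge2 .
\end{equation}
If $K(\mu)\ge2$, then also
\begin{equation}\label{e:up2}
\PP(h^\mu\ge\fm+a)\le C\sup_{\kappa\ge K(\mu)}\kappa^{20}e^{-a\kappa},\qquad0<a\le1 .
\end{equation}
\end{prop}

\begin{proof}
The function $1-e^{-x}$ is subadditive on $[0,\infty)$. Hence \eqref{e:split}, Markov's inequality and \eqref{e:cell} give, whenever $L_Q+s\ge1$ for all $Q$,
\[
\PP(h^\mu\ge\fm+s)\le C\sum_Qq_Q(L_Q+s)\le C\sum_QI'(L_Q+s)^{20}e^{-I(L_Q+s)} .
\]
For $x\ge2$ we have $I(x)\ge I(x-1)+I'(x-1)$ and $I'(x)\le2I'(x-1)$. So for $s\ge2$, each summand is at most $Ce^{-I(L_Q+s-1)}$. Since $I$ is convex and $I(0)=0$, this is at most $Ce^{-I(L_Q)}e^{-I(s-1)}$. Now \eqref{e:m} gives \eqref{e:up1}.

If $K(\mu)\ge2$, then $L_Q\ge1$ for all $Q$. Use $I(L_Q+a)\ge I(L_Q)+aI'(L_Q)$ and $I'(L_Q+a)\le2I'(L_Q)$ in the same way to get \eqref{e:up2}.
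\end{proof}

\begin{proof}[Proof of \eqref{e:up}]
For $s\le\beta^2/4$ the claim follows from \eqref{e:up1}. For $s>\beta^2/4$, take $k=2\sqrt s>\beta$. The function $x^{k/\beta}$ is convex, and $\fm\ge\beta^{-1}\log\mu(\R^2)$ by \eqref{e:L}. So \eqref{e:jensen} and \eqref{e:mom} give
\[
\PP(h^\mu\ge\fm+s)\le e^{-ks}\,\EE e^{k\Upsilon}\le C_\epsilon e^{-\frac43(1-\epsilon/2)s^{3/2}} .
\]
The prefactor is absorbed when $s_0$ is large. This completes the proof of Theorem \ref{t:tails}.
\end{proof}

Proposition \ref{p:spread} and \eqref{e:up2} have the following consequence, uniformly in $T$ and $\mu$:
\begin{equation}\label{e:det}
h^\mu-\fm_T(\mu)\to0\ \text{ in probability as }K(\mu)\to\infty .
\end{equation}

\section{Comparison with the narrow wedge and limit laws}\label{s:last}

\subsection{Proof of Theorem \ref{t:lip}}

Let $\psi$ and $\psi_0$ be the quantile maps of $h^\mu-\fm$ and $\Upsilon$. Both are convex by Lemma \ref{l:convex}. Put $\sigma(x):=\max\{x^{2/3},\beta^{-2/5}x^{4/5}\}$, so that $J(\sigma(x))=x^2$. By Proposition \ref{p:in}(2) and Theorem \ref{t:tails} with $\epsilon=1/2$, we have $|\psi(0)|+|\psi_0(0)|\le C$. For $g\ge C$ they also give
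\[
cg^{4/3}\le\psi_0(g),\qquad c\,\sigma(g)\le-\psi_0(-g)\le C\sigma(g),\qquad\psi(g)\le Cg^{4/3},\qquad-\psi(-g)\le C\sigma(g).
\]
We compare right derivatives. Let $g_1$ be a large universal constant. For $g\ge g_1$, convexity gives
\[
\psi'(g)\le\frac{\psi(2g)-\psi(g)}{g}\le Cg^{1/3},\qquad\psi_0'(g)\ge\frac{\psi_0(g)-\psi_0(0)}{g}\ge cg^{1/3}.
\]
Since $\sigma(bg)\ge b^{2/3}\sigma(g)$ for $b\geq1$, there is a universal $b>1$ such that $\psi_0(-g)-\psi_0(-bg)\ge\sigma(g)$ for $g\ge g_1$. For such $g$, convexity gives
\[
\psi'(-g)\le\frac{\psi(0)-\psi(-g)}{g}\le\frac{C\sigma(g)}{g},\qquad
\psi_0'(-g)\ge\frac{\psi_0(-g)-\psi_0(-bg)}{bg}\ge\frac{c\,\sigma(g)}{g}.
\]
On $[-g_1,g_1]$ we have $\psi'\le\psi'(g_1)\le C$ and $\psi_0'\ge\psi_0'(-g_1)\ge c$.

Thus $\psi'\le C_0\psi_0'$ everywhere, and $\psi_0$ is an increasing bijection of $\R$. The function $\Psi=\fm+\psi\circ\psi_0^{-1}$ has the required properties. The variance bound follows from \eqref{e:data}, since $\Var\Psi(\Upsilon)\le C_0^2\Var\Upsilon\le C$. \qed

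\subsection{Proof of Theorem \ref{t:limit}}

Multiplying $\mu_n$ by a constant, we may assume that $\fm_{T_n}(\mu_n)=0$. Write $h_n=h_{T_n}^{\mu_n}$ and $\beta_n=T_n^{1/3}$. By Theorem \ref{t:tails}, all moments of $h_n$ are bounded. It therefore suffices to prove convergence in law.

\medskip
\noindent\emph{Step 1: choice of the subsequence.} List the cells $Q_{n,1},Q_{n,2},\ldots$ in order of decreasing $\mu_n$-mass. If necessary, pad the list with cells of mass zero, and give those an arbitrary $\nu_Q$. From \eqref{e:m} and $I(s)\le\frac43s^{3/2}$ for $s\geq0$, we get
\begin{equation}\label{e:order}
m_{Q_{n,j}}\le-\big(\tfrac34\log2j\big)^{2/3}.
\end{equation}
Let $\mu_n^{>l}$ be the part of $\mu_n$ outside the first $l$ cells, with the convention $\fm_T(0)=-\infty$. By a diagonal argument, we pass to a subsequence along which the following hold for all $j$ and $l$.
\begin{enumerate}
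\item[(a)] $m_{Q_{n,j}}\to m_j\in[-\infty,0]$ and $\fm_{T_n}(\mu_n^{>l})\to c_l\in[-\infty,0]$.
\item[(b)] The difference of the corners of $Q_{n,j}$ and $Q_{n,l}$ is either eventually constant or tends to infinity.
\item[(c)] The measures $\nu_{Q_{n,j}}$, translated to $[0,1]^2$, satisfy a large deviation principle with speed $\beta_n$ and a good rate function $-f_j$.
\end{enumerate}
For (c) we use that any sequence of probability measures on a compact metric space has such a subsequence \cite[Theorem 3.7]{FK}. The first alternative in (b) is an equivalence relation on indices, whose classes we call clusters.

\medskip
\noindent\emph{Step 2: the heaviest cells.} By (c) and Varadhan's lemma, the functionals $\phi\mapsto\beta_n^{-1}\log\int e^{\beta_n\phi}d\nu_{Q_{n,j}}$ converge on $C([0,1]^2)$ to $\phi\mapsto\sup(\phi+f_j)$. They are $1$-Lipschitz. So by Proposition \ref{p:in}(1) and (5), the variables $h_{Q_{n,j}}$ in any one cluster converge jointly to the corresponding suprema of a single copy of $\cS$.

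If $j$ and $l$ lie in different clusters, then $\Cov(h_{Q_{n,j}},h_{Q_{n,l}})\to0$. This follows from Proposition \ref{p:dec}, because Lemma \ref{l:crude} bounds the fourth moments. By Lemma \ref{l:convex} and \eqref{e:newman}, different clusters are then jointly independent in the limit.

For the $i$th cluster, let $F_i$ be the maximum of the functions $m_j+f_j$, each placed at the limiting relative position of its cell and extended by $-\infty$. If there are fewer than $i$ clusters, let $F_i\equiv-\infty$. Each $F_i$ is upper semicontinuous, being a locally finite maximum of such functions. We have shown that $\max_{j\le l}(m_{Q_{n,j}}+h_{Q_{n,j}})$ converges in law to a variable $H_l$, and that $H_l$ increases to $\sup_i\sup(\cS^{(i)}+F_i)$ as $l\to\infty$.

\medskip
\noindent\emph{Step 3: the remaining cells.} The numbers $c_l$ decrease to a limit $c_*$. If $c_*>-\infty$, then \eqref{e:order} shows that
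\[
\lim_{l\to\infty}\liminf_{n\to\infty}K(\mu_n^{>l})=\infty .
\]
By \eqref{e:det}, $h^{\mu_n^{>l}}$ then tends to $c_*$ in probability as $n\to\infty$ and then $l\to\infty$. If $c_*=-\infty$, the same conclusion follows from \eqref{e:up}. By \eqref{e:split}, $h_n$ differs by at most $\beta_n^{-1}\log(l+1)$ from
\[
\max\Big\{h^{\mu_n^{>l}},\ \max_{j\le l}\big(m_{Q_{n,j}}+h_{Q_{n,j}}\big)\Big\}.
\]
Letting $n\to\infty$ and then $l\to\infty$ proves that $h_n$ converges in law to \eqref{e:H}.

\medskip
\noindent\emph{Step 4: parts (i)--(iii).} If $m_1=-\infty$, then all $F_i\equiv-\infty$ and $H$ is constant. Otherwise $F_i(u)>-\infty$ for some $i$ and $u$. Then $H\ge\cS^{(i)}(u)+F_i(u)$ is unbounded above, and so it is not constant. This proves (i).

For (ii), let $P_n$ and $P$ be the distribution functions of $h_n$ and $H$. If $P$ is continuous, then the concave functions $\Phi^{-1}\circ P_n$ converge pointwise to $\Phi^{-1}\circ P$. Their derivatives then converge almost everywhere on the interval $\{0<P<1\}$. Hence $P_n'\to P'$ almost everywhere on that interval, where $P'$ has integral one. Scheff\'e's lemma gives (ii).

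For (iii), suppose first that $F_i(u)>-\infty$ for only finitely many pairs $(i,u)$. Take $T_n=n$. For each such pair, place an atom of mass $e^{\beta_nF_i(u)}$ at $u+(in,0)$. If $c_*>-\infty$, add a measure with $n$ equal atoms in distinct cells, normalized so that its centering is $c_*$. For this added measure $K\to\infty$, so its contribution tends to $c_*$ by \eqref{e:det}. The argument of Step 2 identifies the joint limit of the other atoms, and so $h^{\mu_n}_{T_n}\to H$ in law. A general $H$ is an increasing limit of variables of this special form, as in the proof of Corollary \ref{c:airy}. A diagonal argument completes the proof. \qed

\begin{thebibliography}{99}
\small
\bibitem{AJRS} T.~Alberts, C.~Janjigian, F.~Rassoul-Agha and T.~Sepp\"al\"ainen. The Green's function of the parabolic Anderson model and the continuum directed polymer. arXiv:2208.11255.
\bibitem{AKQ} T.~Alberts, K.~Khanin and J.~Quastel. The continuum directed random polymer. \emph{J. Stat. Phys.} 154, 2014.
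\bibitem{BCK} Y.~Bakhtin, E.~Cator and K.~Khanin. Space-time stationary solutions for the Burgers equation. \emph{J. Amer. Math. Soc.} 27, 2014.
\bibitem{BBM} G.~Ben Arous, L.~Bogachev and S.~Molchanov. Limit theorems for sums of random exponentials. \emph{Probab. Theory Related Fields} 132, 2005.
\bibitem{B26} Q.~Berger, F.~Caravenna, J.~Clark, A.~Dunlap, Y.~Gu, Z.~Liu, S.~Nakajima, R.~Sun, L.-C.~Tsai, Z.~Xie and N.~Zygouras. The critical 2D KPZ process. arXiv:2610.31614.
\bibitem{BG} A.~Borodin and V.~Gorin. Moments match between the KPZ equation and the Airy point process. \emph{SIGMA} 12, 2016.
\bibitem{CC} M.~Cafasso and T.~Claeys. A Riemann--Hilbert approach to the lower tail of the KPZ equation. arXiv:1910.02493.
\bibitem{CCR} C.~Charlier, T.~Claeys and G.~Ruzza. Uniform tail asymptotics for Airy kernel determinant solutions to KdV and for the narrow wedge solution to KPZ. \emph{J. Funct. Anal.} 283, 2022. arXiv:2111.14569.
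\bibitem{CJ} L.~Chen and J.~J.~Jim\'enez. Spatial covariance of KPZ from flat initial profile. arXiv:2603.14174.
\bibitem{Chen} W.-K.~Chen. A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses. Preprint, 2023.
\bibitem{CGa} I.~Corwin and P.~Ghosal. Lower tail of the KPZ equation. \emph{Duke Math. J.} 169, 2020. arXiv:1802.03273.
\bibitem{CGb} I.~Corwin and P.~Ghosal. KPZ equation tails for general initial data. \emph{Electron. J. Probab.} 25, 2020. arXiv:1810.07129.
\bibitem{CGH} I.~Corwin, P.~Ghosal and A.~Hammond. KPZ equation correlations in time. \emph{Ann. Probab.} 49, 2021. arXiv:1907.09317.
\bibitem{CM} M.~Cranston and S.~Molchanov. Quenched to annealed transition in the parabolic Anderson problem. \emph{Probab. Theory Related Fields} 138, 2007.
\bibitem{DT} S.~Das and L.-C.~Tsai. Fractional moments of the stochastic heat equation. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57, 2021.
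\bibitem{DZ} S.~Das and W.~Zhu. Short- and long-time path tightness of the continuum directed random polymer. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60, 2024.
\bibitem{DOV} D.~Dauvergne, J.~Ortmann and B.~Vir\'ag. The directed landscape. \emph{Acta Math.} 229, 2022.
\bibitem{Der} B.~Derrida. Random-energy model: an exactly solvable model of disordered systems. \emph{Phys. Rev. B} 24, 1981.
\bibitem{Ehr} A.~Ehrhard. Sym\'etrisation dans l'espace de Gauss. \emph{Math. Scand.} 53, 1983.
\bibitem{FK} J.~Feng and T.~G.~Kurtz. \emph{Large Deviations for Stochastic Processes}. Amer. Math. Soc., 2006.
\bibitem{GH} S.~Ganguly and M.~Hegde. Sharp upper tail behavior of line ensembles via the tangent method. arXiv:2208.08922.
\bibitem{GL} P.~Ghosal and Y.~Lin. Lyapunov exponents of the SHE under general initial data. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 59, 2023.
\bibitem{MQR} K.~Matetski, J.~Quastel and D.~Remenik. The KPZ fixed point. \emph{Acta Math.} 227, 2021.
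\bibitem{Mej} O.~Mejane. Upper bound of a volume exponent for directed polymers in a random environment. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 40, 2004.
\bibitem{MV} C.~Mukherjee and S.~R.~S.~Varadhan. Brownian occupation measures, compactness and large deviations. \emph{Ann. Probab.} 44, 2016.
\bibitem{New} C.~M.~Newman. Normal fluctuations and the FKG inequalities. \emph{Comm. Math. Phys.} 74, 1980.
\bibitem{PV} G.~Paouris and P.~Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46, 2018.
\bibitem{Pu} F.~Pu. Spatial minimum of the stochastic heat equation with flat initial data. arXiv:2612.01117.
\bibitem{QRV} J.~Quastel, A.~Ram\'irez and B.~Vir\'ag. KPZ fluctuations in the planar stochastic heat equation. arXiv:2210.13607.
\bibitem{QR} J.~Quastel and C.~A.~Rodriguez. Airy path integral representation for the Kadomtsev--Petviashvili equation. arXiv:2611.31500.
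\bibitem{QS} J.~Quastel and S.~Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem{SV} S.~Sarkar and B.~Vir\'ag. Brownian absolute continuity of the KPZ fixed point with arbitrary initial condition. \emph{Ann. Probab.} 49, 2021.
\bibitem{TW} C.~A.~Tracy and H.~Widom. Level-spacing distributions and the Airy kernel. \emph{Comm. Math. Phys.} 159, 1994.
\bibitem{Tsai} L.-C.~Tsai. Exact lower tail large deviations of the KPZ equation. \emph{Duke Math. J.} 171, 2022.
\bibitem{Vir} B.~Vir\'ag. The heat and the landscape I. arXiv:2008.07241.
\bibitem{Wu} X.~Wu. The KPZ equation and the directed landscape. arXiv:2301.00547.
\end{thebibliography}

\end{document}
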